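\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\E}{{\sf E}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\FF}{{\bf F}}
\newcommand{\B}{{\cal B}}
\newcommand{\I}{{\cal I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{On the homology of a random clique complex\\ below the vanishing threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
DeMarco, Hamm and Kahn showed that, with high probability, the clique complex $X$ of $G_{n,p}$ has $H_1(X;\ZZ/2)=0$ if every edge lies in a triangle. We prove a version that needs no such covering hypothesis and holds in all dimensions and for all coefficients. Once $d=np^{k+1}$ exceeds a large constant, $H_k(X;\ZZ)$ is a direct sum of groups, each read off from a cluster of at most $(1+k/2+\eps)\log n/d$ faces. This is the analogue of the giant component theorem that corresponds to Kahle's conjecture on the vanishing of $H_k$, and it contains that conjecture. We deduce that $H_1(X;\ZZ)$ is torsion-free as soon as $d\to\infty$, while for $k\geq2$ torsion survives until $d$ is of order $\log n$.
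\end{abstract}

\section{Introduction}\label{Intro}

Our aim is to describe the $k$th homology of the clique complex of $G_{n,p}$ from the time a typical $k$-face lies in a large constant number of $(k+1)$-faces (Theorem~\ref{main}). We first recall what is known about its vanishing.

Let $G=G_{n,p}$, and let $X=X(G)$ be the simplicial complex whose faces are the cliques of $G$. For a fixed $k$, put
\[
d=np^{k+1}.
\]
This is roughly the expected number of $(k+1)$-faces containing a given $k$-face. An event holds \emph{w.h.p.} if its probability tends to 1 as $n\to\infty$. The following conjecture of Kahle is recorded in \cite{DHK}.

\begin{conj}\label{CK}
If $k\geq1$ and $\eps>0$ are fixed and $d>(1+\eps)(1+k/2)\log n$, then w.h.p.\ $H_k(X)=0$, with coefficients in $\ZZ$ or in a field.
\end{conj}

Kahle \cite{K14} proved this over $\QQ$. DeMarco, Hamm and Kahn proved the case $k=1$ over $\ZZ/2$, where it says that the triangles of $G$ span its cycle space. Their result is more precise. Let $Q_k$ be the event that each $k$-face of $X$ lies in a $(k+1)$-face.

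\begin{thm}[\cite{DHK}]\label{TDHK}
$\max_p\Pr(Q_1\text{ holds and }H_1(X;\ZZ/2)\neq0)\to0$.
\end{thm}

Baron and Kahn \cite{BK} and Dubroff and Kahn \cite{DK} replaced the triangle by other graphs, still working modulo 2. Over $\ZZ$, Kahle \cite[Theorem 3.4]{K09} showed that $X$ is w.h.p.\ $k$-connected if $np^{2k+1}-(2k+1)\log n\to\infty$. Recently Mehta \cite{Mehta} proved that w.h.p.\ $H_1(X;\ZZ)=0$ for $p\geq n^{-1/2+\eps}$, and $H_k(X;\ZZ)=0$ for $k\geq2$ and $p\geq n^{-2/(4k-1)+\eps}$. For Linial--Meshulam complexes the integral vanishing threshold was found in \cite{HKP,LuP,NP}. Newman and Paquette \cite{NP} also describe the homology slightly below that threshold.

Conjecture~\ref{CK} is modeled on the connectivity threshold for $G_{n,p}$. But $G_{n,p}$ is well understood long before it is connected: once $np$ is a large constant it consists of one giant component and pieces of size $O(\log n/(np))$. We prove the corresponding statement for $H_k$.

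A set $R$ of $k$-faces of a complex is a \emph{stopping set} (the term is from coding theory) if no $(k+1)$-face contains exactly one member of $R$. The support of any cocycle is a stopping set. Two $k$-faces are \emph{adjacent} if they lie in a common $(k+1)$-face, and \emph{components} of a set of $k$-faces refer to this relation. Unions and components of stopping sets are stopping sets. Let
\[
D=\text{the union of all stopping sets of $X$ with at most $\log n$ members}.
\]
For a set $R$ of $k$-faces, let $\Gamma(R)$ be the abelian group generated by the (oriented) members of $R$, with one relation for each $(k+1)$-face: its boundary, with the terms outside $R$ erased.

\begin{thm}\label{main}
For each $k\geq1$ and $\eps>0$ there is a $C$ such that if $d\geq C$, then w.h.p.\ the following hold.
\begin{itemize}
\item[\rm(a)] $D$ contains at most an $\eps$-fraction of the $k$-faces of $X$, and each of its components has at most $(1+\eps)(1+k/2)\log n/d$ members.
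\item[\rm(b)] For every abelian group $A$, each class in $H^k(X;A)$ has exactly one representative supported on $D$.
\item[\rm(c)] $H_k(X;\ZZ)\cong\bigoplus_R\Gamma(R)$, where $R$ runs over the components of $D$.
\end{itemize}
\end{thm}

In the setting of Theorem~\ref{TDHK} this says that for $p\geq C'n^{-1/2}$, every subgraph meeting all triangles evenly is a cut plus a disjoint union of such subgraphs of size $O(\log n/(np^2))$.

The range is optimal up to the value of $C$. Indeed, for $d=1$, counting faces shows that the rank of $H_k$ is more than half the number of $k$-faces, so no small set could play the role of $D$. The constant $1+k/2$ cannot be lowered, since maximal $k$-faces exist until $d\sim(1+k/2)\log n$. Conjecture~\ref{CK} is the case in which the size bound in (a) is less than 1. The case in which it is less than 2 leads to the following extension of Theorem~\ref{TDHK}.

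\begin{cor}\label{cor}
Fix $k\geq1$ and $\eps>0$. If $d\geq(1/2+\eps)(1+k/2)\log n$, then w.h.p.\ $H_k(X;\ZZ)$ is free, with rank equal to the number of maximal $k$-faces. Moreover
\[
\max_p\Pr(Q_k\text{ holds and }H_k(X;\ZZ)\neq0)\to0.
\]
\end{cor}

For smaller $d$ the theorem turns questions about torsion into questions about small subgraphs. The answers for $k=1$ and $k\geq 2$ are quite different.

\begin{thm}\label{tors}
{\rm(a)} Let $k=1$. If $d\to\infty$, then w.h.p.\ $H_1(X;\ZZ)$ is free. For each sufficiently large constant $d$, on the other hand, it has a summand $\ZZ/2$ with probability bounded away from $0$.

\smallskip\noindent
{\rm(b)} Fix $k\geq2$ and $\eps>0$. If $d\to\infty$ and
\[
d\leq\left(\frac{(k-1)(k+4)}{14(k+1)}-\eps\right)\log n,
\]
then w.h.p.\ $H_k(X;\ZZ)$ has a summand $\ZZ/2$.
\end{thm}

Thus for $np^2\to\infty$ the triangle space has the same dimension over every field, even when many edges lie in no triangle. We do not determine the best $C$ in Theorem~\ref{main}, and for $k\geq2$ we locate the end of torsion only up to a constant factor.

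The proof watches homology classes die as vertices are added. A new vertex sees a $p^{k+1}$-fraction of the $k$-faces, so one expects all the vertices together to shrink $H_k$ by a factor of only about $e^{-d}$. The main point (Lemma~\ref{Ltest}) is that the part of $H_k$ carried by cycles avoiding $D$ shrinks much faster: it loses an $\Omega(p^k)$-fraction of its dimension per vertex.

Several ingredients have precedents. Small and large cocycles are treated separately in \cite{DHK}, and the count in \eqref{degsum} is of the local-to-global kind used there and in \cite{KKL}. Mehta \cite{Mehta} extends cocycles over new vertices and uses such vertices to kill classes. Tracking a dimension as faces are added, and reducing the integral problem to polynomially many primes, are ideas of Hoffman, Kahle and Paquette \cite{HKP}. The cones of Section~\ref{Ptest} are a standard device (see \cite{LMM}), and Lemma~\ref{Lred} is in the spirit of the pinning of variables in \cite{ACGM}.

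Section~\ref{Prelim} contains conventions and routine facts. The main lemmas are stated in Section~\ref{MLs} and proved in Sections~\ref{Pdef}--\ref{Ptest}. Section~\ref{Pind} completes the induction on $k$, Section~\ref{Pmain} derives Theorem~\ref{main} and its corollary, and Section~\ref{Coda} treats torsion.

\medskip\noindent
\emph{Usage.} Complexes contain the empty face, and homology is reduced. We write $K(j)$ for the set of $j$-faces of $K$, $K[S]$ for an induced subcomplex, and $K-\B$ for the complex of faces that contain no member of $\B$. A vertex $v\notin\alpha$ \emph{extends} $\alpha$ in $K$ if $\alpha+v:=\alpha\cup\{v\}\in K$. A chain \emph{avoids} a set of faces if its support is disjoint from that set. A \emph{$q$-random} set contains each element independently with probability $q$. Logarithms are natural.

\section{Preliminaries}\label{Prelim}

The induction changes $n$ but not $p$, so we take $p\to0$ as the asymptotic parameter. Until Section~\ref{Pmain}, all vertex sets have size $p^{-O(1)}$, and ``polynomially many'' means $p^{-O(1)}$. We fix an integer $\ell=\Theta(\log(1/p))$. For a complex $K$, let $D_k(K)$, or just $D(K)$, be the union of the stopping sets of at most $\ell$ of its $k$-faces. A stopping set restricts to a stopping set of any subcomplex, so
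\begin{equation}\label{mono}
D(K)\cap K'\sub D(K')\qquad\text{whenever }K'\sub K.
\end{equation}

An event holds \emph{w.o.p.} (with overwhelming probability) if it fails with probability $p^{\omega(1)}$. Each $o(\cdot)$ stands for a deterministic bound, uniform over the objects being quantified. Our statements concern arbitrary sequences of instances, so they hold uniformly over any family satisfying the hypotheses uniformly (consider the worst instance for each $p$). We may therefore apply them conditionally, and to polynomially many instances at once. By Markov's inequality, if an event involving $G$ and some further random choices holds w.o.p., then w.o.p.\ its conditional failure probability given $G$ is $p^{\omega(1)}$.

We use the Chernoff and Azuma inequalities as in \cite[Chapter 2]{JLR}, and the following.

\begin{prop}\label{cliques}
Fix $j$ and suppose $n=\Omega(p^{-j/2})$. For any given family ${\cal A}$ of $j$-sets of vertices, w.o.p.\ the number of cliques of $G$ in ${\cal A}$ is $(|{\cal A}|+o(n^j))p^{\binom j2}$.
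\end{prop}

\begin{proof}
Kim and Vu \cite{KV} prove the following. Let $f$ be a multilinear polynomial of fixed degree $m$, with nonnegative coefficients, in $N$ independent indicators. Let $E'$ be the largest expectation of a partial derivative of positive order, and $E=\max\{\E f,E'\}$. Then for $\lambda>1$ we have $|f-\E f|=O(\lambda^m\sqrt{EE'})$ outside an event of probability $O(N^{m-1}e^{-\lambda})$. In our case $E=O(n^jp^{\binom j2})$ and $E'=O(p\cdot n^jp^{\binom j2})$, because $n^ip^{\binom i2}=\Omega(1/p)$ for $2\leq i\leq j$. Take $\lambda=\ell^2$. (For $j=1$ there is nothing to prove.)
\end{proof}

We will need to forbid a few faces in advance. A complex $Y$ on a ground set $V$ of size $n$ is \emph{$k$-full} if each face of size at most $k+1$, including the empty face, is extended by all but $o(n)$ elements of $V$. Such a $Y$ contains all but $o(n^j)$ of the $j$-sets for each $j\leq k+2$, and its vertex links are $(k-1)$-full. A family of $j$-sets is \emph{sparse} if each $(j-1)$-set lies in $o(n)$ of its members.

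\begin{prop}\label{full}
Let $Y$ be $k$-full.
\begin{itemize}
\item[\rm(a)] If $\B$ is sparse, then $Y-\B$ is $k$-full.
\item[\rm(b)] If $\B\sub Y(k)$ and $|\B|=o(n^{k+1})$, then some $k$-full subcomplex of $Y$ is disjoint from $\B$.
\item[\rm(c)] Each $(k-1)$-full subcomplex of $Y$ has the same $k$-skeleton as some $k$-full subcomplex of $Y$.
\end{itemize}
\end{prop}

\begin{proof}
Part (a) is immediate. For (c), add the $(k+1)$-faces of $Y$ whose boundaries are present. For (b), choose $\eta=o(1)$ with $|\B|\leq\eta^{k+2}n^{k+1}$. Let $\B_{k+1}=\B$, and let $\B_j$ consist of the $j$-sets lying in more than $\eta n$ members of $\B_{j+1}$. Then $|\B_j|=O(\eta^{j+1}n^j)$, so $\B_0$ is empty. The complex $Y-\bigcup_j\B_j$ is $k$-full.
\end{proof}

Call $T\sub V$ \emph{typical} if each face of $Y$ of size at most $k+1$ is extended by all but $o(|T|)$ elements of $T$. Then $Y[T\cup A]$ is $k$-full whenever $|A|=o(|T|)$. Sets of size $\Omega(n)$ are typical. If $nq\gg\ell$, then by Chernoff's inequality a $q$-random set is w.o.p.\ typical and of size $(1+o(1))nq$.

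\section{Main lemmas}\label{MLs}

From now until Section~\ref{Pmain} we assume that $k\geq0$ is fixed, $Y$ is a given $k$-full complex on $V$, and
\[
|V|=n,\qquad d=np^{k+1}\to\infty,\qquad K=X\cap Y.
\]
We put $\mu=n^{k+1}p^{\binom{k+1}2}$, the order of magnitude of $|K(k)|$. Here is the statement to be proved by induction on $k$.

\begin{thm}\label{ind}
W.o.p., with integer coefficients,
\begin{itemize}
\item[\rm(a)] every $k$-cycle of $K$ that avoids $D(K)$ is a boundary in $K$;
\item[\rm(b)] every $(k-1)$-cycle of $K$ is the boundary of a chain that avoids $D(K)$.
\end{itemize}
\end{thm}

Call a $k$-cocycle, with coefficients in any abelian group, \emph{tame on} a subcomplex $K'$ if its restriction to $K'$ is cohomologous to a cocycle supported on $D(K')$. By \eqref{mono}, tameness passes to subcomplexes. The conclusions of Theorem~\ref{ind} imply that
\begin{equation}\label{conseq}
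\begin{gathered}
\text{each class in $H^k(K;A)$ has a unique representative supported on $D(K)$,}\\
\text{and }\ H_k(K;\ZZ)\cong\Gamma(D(K)).
\end{gathered}
\end{equation}
To see this, write $D=D(K)$. By (b), for each $\sigma\in D$ there is a cycle $y_\sigma$ whose restriction to $D$ is $\sigma$. So restriction to $D$ maps $H_k(K;\ZZ)$ onto $\Gamma(D)$, and it is injective by (a). Given a cocycle $f$, define $f'(\sigma)=f(y_\sigma)$ for $\sigma\in D$, and $f'=0$ elsewhere. By (a), $f-f'$ vanishes on all integral cycles. It therefore factors through the group of $(k-1)$-boundaries. By (b) this is the group of $(k-1)$-cycles, a direct summand of the chain group, so $f-f'$ is a coboundary. Finally, a coboundary supported on $D$ vanishes on each $y_\sigma$, and hence is zero.

If $d\gg\ell$, then w.o.p.\ each $k$-face of $K$ lies in more than $\ell$ faces of dimension $k+1$, and so $D(K)=\emptyset$. Thus Theorem~\ref{ind} in dimension $j$ gives, for $j$-full $Y$,
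\begin{equation}\label{van}
np^{j+1}\gg\ell\quad\Longrightarrow\quad H_j(K;\ZZ)=0\ \text{ w.o.p.}
\end{equation}

Our first lemma controls $D(K)$. It also provides an upper bound for $D(K)$ inside a set $S$ that does not depend on the edges within $S$. For $\sigma\in Y$, let $K^\sigma$ be the complex obtained in place of $K$ when all pairs from $\sigma$ are added to $G$. For disjoint $S,T\sub V$, put
\[
D^*(S,T)=D_k^*(S,T)=\{\sigma\in Y[S](k):\ \sigma\in D_k(K^\sigma[T\cup\sigma])\}.
\]
This family is determined by the edges meeting $T$, so it is independent of $G[S]$. By \eqref{mono} it contains $D(K)\cap K[S]$. Call a set of $k$-faces \emph{$\eta$-thin} if each $(k-1)$-face lies in at most $\eta np^k$ of its members, and \emph{thin} if it is $o(1)$-thin.

\begin{lemma}\label{Ldef}
{\rm(a)} If $T$ is typical, $|T|p^{k+1}\to\infty$ and $|S|\gg\ell$, then w.o.p.\ $D^*(S,T)$ is sparse on the ground set $S$.

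\smallskip\noindent
{\rm(b)} W.o.p.\ $D(K)$ is thin.

\smallskip\noindent
{\rm(c)} For any given $\eta=o(1)$, w.o.p.\ every component of every $\eta$-thin stopping set of $K$ has at most $\ell$ members. In particular such stopping sets are contained in $D(K)$.
\end{lemma}

For the remaining three lemmas, \emph{assume that $k\geq1$ and that Theorem~\ref{ind} holds in dimensions less than $k$.} The first says that tameness spreads.

\begin{lemma}\label{Lext}
Let $T\sub V$ have size $\Omega(n)$, and let $Y'\sub Y[T]$ be $k$-full on $T$ and independent of $G[T]$. Then w.o.p.\ every $k$-cocycle of $K$, with any coefficients, that is tame on $X\cap Y'$ is tame on $K$.
\end{lemma}

In the next two lemmas $\FF$ is a field, which may depend on $p$ but not on $G$. Given $U\sub T\sub V$, call $\sigma\in Y(k)$ \emph{reducible} if some $\FF$-boundary of $K^\sigma[T\cup\sigma]$ is supported on faces inside $U\cup\sigma$ and has a nonzero coefficient at $\sigma$. All the other faces of this boundary meet $U$. So a cocycle that vanishes on the faces meeting $U$ also vanishes on all reducible faces of $K$.

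\begin{lemma}\label{Lred}
Let $q=\Theta(p)$ with $q\leq p/4$. Let $T$ be a $\frac12$-random subset of $V$ and $U$ a $2q$-random subset of $T$. Then w.o.p.
\[
\E[\,\text{number of irreducible $k$-faces of $K$}\mid G\,]=o(\mu).
\]
\end{lemma}

Finally we have the estimate mentioned in the introduction.

\begin{lemma}\label{Ltest}
Let $Y_0\sub Y$ be a given $(k-1)$-full complex. Let $W\sub H_k(K;\FF)$ be the space of classes of cycles avoiding $D(K)$. For $S\sub V$, let $W(S)$ be the space of classes of those of these cycles that lie in $Y_0[S]$. Then w.o.p.\ $G$ is such that, for every linear map $\varphi$ defined on $W$,
\[
\E_S\dim\varphi(W(S))\geq c\,p^k\dim\varphi(W).
\]
Here $S$ is a $p$-random subset of $V$ and $c>0$ depends only on $k$.
\end{lemma}

\section{Proof of Lemma \ref{Ldef}}\label{Pdef}

Fix $t\to\infty$ with $t^{k+1}=o(d)$. Recall that a graph is $t$-degenerate if each of its subgraphs has a vertex of degree at most $t$. On $u$ vertices such a graph has at most $tu$ edges and at most $t^ku$ cliques of size $k+1$. W.o.p.
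\begin{equation}\label{degen}
\text{every set of at most $2\ell^2$ vertices induces a $t$-degenerate graph.}
\end{equation}
This remains true if we prescribe a $k$-degenerate graph on some set $Q$. Indeed, a failure requires $u\leq2\ell^2$ vertices spanning at least $(t/2-k)u$ random edges, which has probability at most $\sum_{u\geq1}[n(4\ell^4p)^{t/2-k}]^u$.

Suppose $G[Q]$ is prescribed. A set $U\supseteq Q$ is \emph{grown from $Q$} if the vertices of $U\sm Q$ can be ordered so that each is joined to all of some $(k+1)$-clique among $Q$ and the earlier vertices. The \emph{excess} of $U$ is the number of edges of $G[U]$ outside $Q$, minus $(k+1)|U\sm Q|$. The vertex set of a connected family of $k$-faces is grown from any member of the family.

An \emph{$s$-configuration} is a pair $(U,R)$ in which $U$ is grown from $Q$, $|U|\leq s+k+1$, $G[U]$ is $t$-degenerate, and $R$ is a set of $s$ faces from $K[U](k)$. Let $N(U,R)$ be the number of vertices outside $U$ that extend some member of $R$ in $K$.

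\begin{prop}\label{count}
Let $1\leq s\leq\ell^2$, and let $x\geq0$ be fixed. The expected number of $s$-configurations with excess at least $x$ and $N(U,R)=0$ is at most $p^xe^{-(1-o(1))ds}$. The expected number with $N(U,R)\leq ds/2$ is at most $e^{-ds/9}$.
\end{prop}

\begin{proof}
Explore $U$, keeping a list of the $(k+1)$-cliques among the vertices seen so far and a pointer into the list. Initially the seen vertices are those of $Q$. If some unseen vertex of $U$ is joined to all of the current clique, see the least such vertex, record its additional edges to seen vertices, and append the new cliques to the list in lexicographic order. Otherwise advance the pointer. Since $U$ is grown from $Q$, all of it is eventually seen.

The steps form a word in three letters (advance, new vertex, additional edge) of length at most $(t^k+t+1)|U|$. There are $e^{o(d)s}$ such words. A new vertex has at most $n$ choices and requires $k+1$ edges. An additional edge has at most $s+k+1$ choices and requires one edge. All these edges are distinct, and the number of additional edges is the excess. So the expected number of sets $U$ with a given word and excess at least $x$ is at most
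\[
d^{s+k+1}((s+k+1)p)^x=p^xe^{o(d)s}.
\]
Given $G[U]$, there are at most $2^{t^k|U|}=e^{o(d)s}$ choices for $R$.

Now condition on $G[U]$. If $w\notin U$ extends $j_w$ members of $R$ in $Y$, then it extends at least one of them in $K$ with probability at least $j_wp^{k+1}-\binom{j_w}2p^{k+2}=(1-o(1))j_wp^{k+1}$. These events are independent, and $\sum_wj_w=(1-o(1))sn$. Thus $N(U,R)$ is a sum of independent indicators with mean $(1-o(1))ds$. It is zero with probability at most $e^{-(1-o(1))ds}$, and is at most $ds/2$ with probability at most $e^{-(1-o(1))ds/8}$.
\end{proof}

\noindent\emph{Proof of} (a).
Fix a $k$-set $\tau\sub S$ and distinct $u_1,\dots,u_\ell\in S\sm\tau$, and suppose that every $\sigma_i=\tau+u_i$ is in $D^*(S,T)$. This event does not depend on the graph on $Q=\bigcup\sigma_i$, so we may prescribe that graph to be the union of the cliques $\sigma_i$.

Each $\sigma_i$ lies in a connected stopping set $R_i$ of $K[T\cup\sigma_i]$ of size at most $\ell$. Let $R=\bigcup R_i$ and $s=|R|$, so $\ell\leq s\leq\ell^2$. The vertex set $U$ of $R$ is grown from $Q$ and has size at most $s+k$. No vertex of $T\sm U$ extends a member of $R_i$, since the resulting face would contain just one member of $R_i$. By \eqref{degen} and Proposition~\ref{count}, applied on the ground set $T\cup Q$, our event has probability $p^{\omega(1)}$. That is, its probability is at most $\delta^\ell$ for some $\delta=o(1)$.

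Choose $\eta=o(1)$ with $\delta=o(\eta)$ and $\eta|S|\geq\ell$. By Markov's inequality, the probability that $\tau$ lies in at least $\eta|S|$ members of $D^*(S,T)$ is at most
\[
\delta^\ell\binom{|S|}{\ell}\Big/\binom{\lceil\eta|S|\rceil}{\ell}\leq(e\delta/\eta)^\ell=p^{\omega(1)}.
\]

\noindent\emph{Proof of} (b).
Given a $k$-set $\tau$, split $V\sm\tau$ into halves $S_1,S_2$. By (a), w.o.p.\ only $o(n)$ vertices $u\in S_1$ have $\tau+u\in D^*(S_1\cup\tau,S_2)$. Each of them is joined to all of $\tau$ independently with probability $p^k$, and $np^k\gg\ell$. So w.o.p.\ only $o(np^k)$ vertices $u\in S_1$ have $\tau+u\in D(K)$. The same holds for $S_2$.

\medskip\noindent\emph{Proof of} (c).
Let $\gamma=1/(8k+8)$. We claim that w.o.p., for each $k$-set $\tau$, any $a\leq\eta np^k$ common neighbors of $\tau$ span at most $\gamma da$ edges. W.o.p.\ $\tau$ has at most $2np^k$ common neighbors. Given these, and writing $y=a/(np^k)\leq\eta$, the probability of a violation of size $a$ is at most
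\[
\left[\frac{2e}{y}\left(\frac{ey}{2\gamma}\right)^{\gamma d}\right]^a\leq y^{\gamma da/2}\leq p^{\gamma d/2}.
\]
The last step uses that $y^a$ decreases with $a$ in this range, and that $1/(np^k)\leq p$. The claim follows.

Let $R$ be a connected $\eta$-thin stopping set. Put $R_\tau=\{u:\tau+u\in R\}$, and let $\deg\sigma$ be the number of vertices extending $\sigma$ in $K$. If $w$ extends $\sigma\in R$, then $\sigma+w$ contains a second member $\sigma-u+w$ of $R$, and $uw$ is an edge inside $R_{\sigma-u}$. Hence
\begin{equation}\label{degsum}
\sum_{\sigma\in R}\deg\sigma\leq2\sum_\tau|E(G[R_\tau])|\leq2\gamma d(k+1)|R|=d|R|/4.
\end{equation}

Suppose $|R|>\ell$, and take a rooted spanning tree of the adjacency relation on $R$. Its edges can be partitioned into subtrees with between $\ell$ and $3\ell$ edges each. (While more than $3\ell$ edges remain, take a lowest node with at least $\ell$ edges below it, and cut off branches at that node having between $\ell$ and $2\ell$ edges in total.) Assign to each edge its lower end. By \eqref{degsum}, some subtree, with $s$ edges say, is assigned faces whose degrees sum to at most $ds/2$. These faces, with the vertex set of the whole subtree, form an $s$-configuration with $N(U,R)\leq ds/2$, where $Q$ is a $k$-face. (Here we use \eqref{degen}.) By Proposition~\ref{count}, the probability that one exists is at most $\mu\sum_{s\geq\ell}e^{-ds/9}=p^{\omega(1)}$.\qed

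\section{Proof of Lemma \ref{Lext}}\label{Pext}

First suppose $Y'=Y[T]$. Adding vertices one at a time, we may assume that $V=T+x$, where $x$ is a vertex of $Y$. Condition on the neighborhood $S$ of $x$ in $G$, which is w.o.p.\ typical and of size $(1+o(1))np$. By Lemma~\ref{Ldef}(a) and Proposition~\ref{full}(a), the complex
\[
Y_x=\lk_Y(x)[S]-D^*(S,T\sm S)
\]
is w.o.p.\ $(k-1)$-full on $S$. It is independent of $G[S]$, and $|S|p^k\to\infty$. So Theorem~\ref{ind} and Lemma~\ref{Ldef}(b) apply in dimension $k-1$ to $L=X\cap Y_x$. Note that $L$ has the same $(k-1)$-skeleton as $\lk_K(x)$, and contains no member of $D(K[T])$.

Let $f$ be a cocycle of $K$ that is tame on $K[T]$. After subtracting a coboundary, we may assume that $f$ vanishes on the faces of $K[T]$ outside $D(K[T])$. Put $f_x(\tau)=f(x\tau)$ for $\tau\in L(k-1)$. For $\sigma\in L(k)$ we have $\delta f_x(\sigma)=f(\sigma)=0$. So by \eqref{conseq}, $f_x=\delta g+h$ with $h$ supported on $D_{k-1}(L)$.

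Add to $f$ the coboundary of the cochain that takes the value $g(\rho)$ on each face $x\rho$ and vanishes on faces not containing $x$. This replaces $f_x$ by $h$ and changes nothing on $K[T]$. The support of $f$ is now thin. Indeed, a $(k-1)$-face not containing $x$ lies in at most $o(np^k)+1$ of its members, by Lemma~\ref{Ldef}(b) for $K[T]$. One containing $x$ lies in $o(|S|p^{k-1})=o(np^k)$ members, by Lemma~\ref{Ldef}(b) for $L$. By Lemma~\ref{Ldef}(c), the support is contained in $D(K)$, as required.

For general $Y'$, split $T$ into halves $T_1,T_2$ and put
\[
Y''=\{\alpha\in Y[T]:\ \alpha\cap T_1\in Y'\}.
\]
This complex is $k$-full on $T$ and independent of $G[T]$. It agrees with $Y'$ on $T_1$ and with $Y$ on $T_2$. A cocycle tame on $X\cap Y'$ is tame on $X\cap Y''[T_1]$. By the first case it is tame on $X\cap Y''$, and hence on $K[T_2]$. By the first case again, it is tame on $K$.\qed

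\section{Proof of Lemma \ref{Lred}}\label{Pred}

Put $M=q^{k+1}\mu$, so that $nM=\Theta(d\mu)$. Let $I$ be the number of irreducible $k$-faces of $K[U]$. Given $G$, the reducibility of $\sigma$ depends only on $U\sm\sigma$ and $T\sm\sigma$, and so is independent of the event $\sigma\sub U$. It is therefore enough to show that w.o.p.\ $\E[I\mid G]=o(M)$.

Let $r$ be the rank of the map $H_k(K[U];\FF)\to H_k(K[T];\FF)$. The irreducible faces of $K[U]$ are linearly independent modulo the boundaries of $K[T]$, so $I\leq r+|K[U](k-1)|$. By Proposition~\ref{cliques}, w.o.p.\ $|K[U](k-1)|=O(M/d)$ and $r\leq|K[U](k)|\leq M$. Hence w.o.p.
\begin{equation}\label{Ibd}
I\leq\min\{r,M\}+o(M).
\end{equation}

We may generate $U$ as a $4q$-random subset of a $\frac12$-random subset $T_0$ of $T$. Condition on $T_0$, $T$ and $G[T_0]$; w.o.p.\ $|T\sm T_0|\geq n/5$. Process the vertices $v\in T\sm T_0$ in order. Since $4q\leq p$, we can randomly thin the neighborhood of $v$ in $T_0$ to obtain a copy $U_v$ of $U$, these copies being independent.

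For $A\sub T_0$ let $Z(A)$ be the space of $k$-cycles of $K[A]$. Let $Z_v\sub Z(U_v)$ consist of the cycles lying in $\lk_Y(v)$. These bound in $K[T]$. Define
\[
\rho_v(A)=\min\Big\{M,\ \dim\Big(Z(A)\bmod\sum_{w<v}Z_w\Big)\Big\}.
\]
The function $\rho_v$ is determined before $v$ is processed, and $\rho_v(U)\geq\min\{r,M\}$ for every value of $U$.

The codimension of $Z_v$ in $Z(U_v)$ is at most the number of $\sigma\in K[U_v](k)$ with $\sigma+v\notin Y$. The dimensions of the spaces $Z_v\bmod\sum_{w<v}Z_w$ sum to at most $|K(k)|$. So by Proposition~\ref{cliques}, w.o.p.
\[
\sum_v\rho_v(U_v)\leq|K(k)|+(k+2)\,|X(k+1)\sm Y|=O(\mu)+o(d\mu)=o(nM).
\]
By Azuma's inequality, w.o.p.\ $\sum_v\E_U\rho_v(U)\leq\sum_v\rho_v(U_v)+n^{2/3}M$. It follows that w.o.p.
\[
\E[\min\{r,M\}\mid G,T_0,T]=o(M).
\]
Together with \eqref{Ibd} this proves the lemma, since $I$ is polynomially bounded and the exceptional events w.o.p.\ have conditional probability $p^{\omega(1)}$ given $G$.\qed

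\section{Proof of Lemma \ref{Ltest}}\label{Ptest}

We will find $O(p^{-k})$ random sets $S_i$, each of density at most $p$, such that the spaces $W(S_i)$ are likely to span $W$.

By Proposition~\ref{full}(c) we may assume that $Y_0$ is $k$-full. We construct complexes $Y_0\supseteq Y_1\supseteq Y_2\supseteq Y_3$ on decreasing ground sets, and write $K_i=X\cap Y_i$. Each $Y_i$ will be independent of the graph on its own ground set, given the auxiliary random sets.

Split $V$ into halves $V_1,V_2$, and let $Y_1=Y_0[V_1]-D^*(V_1,V_2)$. W.o.p.\ this is $k$-full on $V_1$, and $K_1$ contains no member of $D(K)$. Color the vertices of $V_1$ independently and uniformly with $b=\lceil(k+5)/p\rceil$ colors. Let $S_0$ and $U$ be the first two color classes.

\medskip\noindent\emph{Cones.}
Let $V'=V_1\sm S_0$ and
\[
Y_2=Y_1[V']-D^*_{k-1}(V',S_0),
\]
where $D^*_{k-1}$ is computed for $Y_1$. W.o.p.\ $S_0$ is typical for $Y_1$ and $|S_0|p^k=\Theta(d)$. So by Lemma~\ref{Ldef}(a) in dimension $k-1$, w.o.p.\ $Y_2$ is $k$-full on $V'$. Also, w.o.p.\ the induction hypothesis applies to all the complexes $K_1[S_0\cup\rho]$ with $|\rho|\leq k$.

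For each $\rho\in K_2(j)$, where $-1\leq j\leq k-1$, we choose a $(j+1)$-chain $c(\rho)$ of $K_1[S_0\cup\rho]$ such that
\begin{equation}\label{cone}
\partial c(\rho)=\rho-c(\partial\rho),
\end{equation}
with $c$ extended linearly. We proceed by induction on $j$; at each stage the right side of \eqref{cone} is a $j$-cycle of $K_1[S_0\cup\rho]$.
\begin{itemize}
\item For $j<k-2$ the cycle bounds by \eqref{van}. (If $j=-1$ we just need a vertex.)
\item For $j=k-2$, Theorem~\ref{ind}(b) in dimension $k-1$ lets us choose $c(\rho)$ avoiding $D_{k-1}(K_1[S_0\cup\rho])$.
\item For $j=k-1$ the cycle avoids $D_{k-1}(K_1[S_0\cup\rho])$. This holds for $\rho$ by the definition of $Y_2$, and for $c(\partial\rho)$ by the previous case and \eqref{mono}. So the cycle bounds, by Theorem~\ref{ind}(a) in dimension $k-1$.
\end{itemize}
It follows that for each $\sigma\in K_2(k)$,
\begin{equation}\label{zsig}
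z_\sigma:=\sigma-c(\partial\sigma)\quad\text{is a $k$-cycle of $K_1[S_0\cup\sigma]$.}
\end{equation}

\noindent\emph{Reducible faces.}
Given $S_0$, the set $U$ is a $q$-random subset of $V'$, where $q=1/(b-1)\leq p/4$. Enlarge it at random to a set $T\sub V'$ so that $(U,T)$ is distributed as in Lemma~\ref{Lred}, and consider reducibility for $Y_2$. By that lemma and Markov's inequality, there is an $\eta=o(1)$ such that the event
\[
{\cal A}=\{\text{$K_2$ has at most $\eta\mu$ irreducible $k$-faces}\}
\]
satisfies $\Pr({\cal A}\mid G)\geq3/4$ w.o.p.

Let $T'=V'\sm T$, which w.o.p.\ has size $\Omega(n)$, and let $\I$ be the set of irreducible $k$-faces of $Y_2[T']$. Given $S_0,U,T$, the family $\I$ is independent of $G[T']$. So by Proposition~\ref{cliques}, w.o.p.\ ${\cal A}$ implies $|\I|=o(n^{k+1})$. Whenever this bound on $|\I|$ holds, use Proposition~\ref{full}(b), without looking at $G[T']$, to choose a $k$-full $Y_3\sub Y_2[T']$ all of whose $k$-faces are reducible. By Lemma~\ref{Lext}, w.o.p.
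\begin{equation}\label{spread}
\text{every cocycle of $K$ that is tame on $K_3$ is tame on $K$.}
\end{equation}
Thus w.o.p.\ $G$ is such that, with conditional probability at least $1/2$, the chains $c(\rho)$ and the complex $Y_3$ exist and \eqref{spread} holds.

\medskip\noindent\emph{Spanning.}
Let $S_1,\dots,S_m$, where $m\leq b^k$, be the unions of $S_0$, $U$ and $k$ further color classes. We claim that on the event just described, the spaces $W(S_i)$ span $W$. By duality it is enough to show that an $\FF$-cocycle $f$ of $K$ vanishing on every $W(S_i)$ vanishes on $W$.

Subtract from $f$ the coboundary of the cochain that equals $f\circ c$ on $K_2(k-1)$ and zero elsewhere. Then $f(\sigma)=f(z_\sigma)$ for all $\sigma\in K_2(k)$. If $\sigma$ meets $U$, then $S_0\cup\sigma$ lies in some $S_i$. By \eqref{zsig} the class of $z_\sigma$ is then in $W(S_i)$, and so $f(\sigma)=0$. Hence $f$ vanishes on all reducible faces of $K_2$, and in particular on $K_3$. By \eqref{spread}, $f$ is tame on $K$, so it vanishes on $W$. This proves the claim.

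Each $S_i$ is a $(k+2)/b$-random subset of $V_1$, independent of $G$. It can therefore be coupled to lie inside a $p$-random subset $S$ of $V$. So for $G$ as above and any $\varphi$,
\[
\tfrac12\dim\varphi(W)\leq\sum_{i=1}^m\E\dim\varphi(W(S_i))\leq b^k\,\E_S\dim\varphi(W(S)).\qquad\qed
\]

\section{Proof of Theorem \ref{ind}}\label{Pind}

Let $k=0$. If $\eta\to0$ slowly enough, then any two disjoint sets of at least $\eta n$ vertices of $K$ are joined by an edge of $K$, except with probability at most $4^ne^{-\eta^2nd/2}$. So w.o.p.\ one component of the graph of $K$ contains all but $o(n)$ vertices. The other vertices form a thin stopping set, which lies in $D(K)$ by Lemma~\ref{Ldef}(c). This gives (a). Part (b) says that some vertex is outside $D(K)$, which follows from Lemma~\ref{Ldef}(b).

Now let $k\geq1$, and assume the theorem in lower dimensions.

\medskip\noindent\emph{Part} (b).
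By \eqref{van}, w.o.p.\ $H_{k-1}(K;\ZZ)=0$. So it suffices to show that for each $\sigma\in K(k)$, the cycle $\partial\sigma$ bounds a chain avoiding $D(K)$. For each $(k+1)$-set $\sigma$, fix a set $S\supseteq\sigma$ of size $\lfloor n/2\rfloor$. The complex $Y[S]-D^*(S,V\sm S)$ is w.o.p.\ $k$-full and is independent of $G[S]$. By \eqref{van}, w.o.p.\ $\partial\sigma$ bounds in $K[S]-D^*(S,V\sm S)$, which contains no member of $D(K)$.

\medskip\noindent\emph{Part} (a) \emph{over a field.}
We show that for any field $\FF$, possibly depending on $p$,
\begin{equation}\label{field}
\text{w.o.p.\ every $\FF$-valued $k$-cocycle of $K$ is tame on $K$.}
\end{equation}
By linear algebra, all $\FF$-cocycles of a complex are tame if and only if all $\FF$-cycles avoiding its set $D$ are boundaries.

Let $V_0$ be half of $V$. For each vertex $v\notin V_0$ of $Y$, apply Lemma~\ref{Ltest} to $Y[V_0]$ with $Y_0=\lk_Y(v)[V_0]$. Write $W_v(S)$ for the corresponding subspaces of $W\sub H_k(K[V_0];\FF)$. Condition on a graph $G[V_0]$ for which all these conclusions hold.

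Reveal the neighborhoods $N(v)\cap V_0$ one at a time, and at each step factor out $W_v(N(v)\cap V_0)$ from the current quotient of $W$. The classes factored out lie in the link of $v$, and so vanish in $K$. By Lemma~\ref{Ltest}, each step multiplies the expected dimension by at most $1-cp^k$. There are at least $n/3$ steps, so the final quotient is nonzero with probability at most
\[
n^{k+1}\exp[-cnp^k/3]=p^{\omega(1)}.
\]
Thus w.o.p.\ every cocycle of $K$ vanishes on $W$, which means that it is tame on $K[V_0]$. Lemma~\ref{Lext} now gives \eqref{field}.

\medskip\noindent\emph{Part} (a) \emph{over $\ZZ$.}
Split $V$ into thirds $V_1,V_2,V_3$, condition on the edges meeting $V_3$, and let
\[
K_i=K[V_i]-D^*(V_i,V_3)\qquad(i=1,2).
\]
These complexes are independent and contain no member of $D(K)$. W.o.p.\ \eqref{field} and Lemma~\ref{Lext} apply to them. Call a field \emph{good} for $K_i$ if all cocycles of $K_i$ over that field are tame.

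Let $\pi$ be restriction to $D(K_1)$, and let $\partial_j$ be the boundary maps of $K_1$. A field is good for $K_1$ exactly when the space of $k$-cycles avoiding $D(K_1)$ has dimension $\operatorname{rank}\partial_{k+1}-\operatorname{rank}\pi\partial_{k+1}$. This is an equation among the ranks of three $\{0,\pm1\}$-matrices of polynomial size. W.o.p.\ $\QQ$ is good for $K_1$. Fix a largest nonsingular square submatrix of each of the three matrices. Then $\ZZ/r$ is good for $K_1$ unless the prime $r$ divides one of their determinants. By Hadamard's inequality there are only polynomially many such primes. They are independent of $K_2$, so by \eqref{field}, w.o.p.\ all of them are good for $K_2$. Hence w.o.p.\ \emph{every prime field is good for $K_1$ or for $K_2$.}

Suppose that the subgroup $W\sub H_k(K;\ZZ)$ represented by cycles avoiding $D(K)$ is nonzero. Then for some prime $r$ there is a nonzero homomorphism $\chi$ from $W$ to $\frac1r\ZZ/\ZZ\sub\QQ/\ZZ$. The cycles avoiding $D(K)$ form a direct summand of the chains avoiding $D(K)$. So $\chi$ is induced by a $\frac1r\ZZ/\ZZ$-valued homomorphism $f$ on these chains.

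This $f$ vanishes on the boundaries in its domain, so we may extend it by zero on all boundaries of $K$. Since $\QQ/\ZZ$ is divisible, we may then extend it to all $k$-chains. The result is a $\QQ/\ZZ$-cocycle of $K$ whose values on $K_1$ and $K_2$ lie in $\frac1r\ZZ/\ZZ$. It is tame on one of these complexes, and so, by Lemma~\ref{Lext}, on $K$. But then it vanishes on $W$, a contradiction.\qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{Pmain}

If $p\geq n^{-1/(2k+2)}$, then w.h.p.\ $X$ is $k$-connected, by Kahle's theorem quoted in Section~\ref{Intro}. Also each $k$-face lies in more than $\log n$ faces of dimension $k+1$, so $D=\emptyset$. We may therefore assume $p<n^{-1/(2k+2)}$, and also $\eps<1$.

It is enough to show that along every sequence with $d\to\infty$, the conclusions of Theorem~\ref{main} eventually fail with probability at most $n^{-\eps/2}$. For if no $C$ worked, we could choose a sequence violating this. So we may apply the preceding sections, with $Y$ the full simplex and $\ell=\lfloor\log n\rfloor$.

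Parts (b) and (c) hold w.o.p.\ by \eqref{conseq}. Here $\Gamma(D)=\bigoplus_R\Gamma(R)$, because no $(k+1)$-face contains members of two components of $D$. By Lemma~\ref{Ldef}, w.o.p.\ $D$ is thin, so that $|D|=o(\mu)$, and its components have at most $\ell$ members.

Assume \eqref{degen}. A component $R$ of size $s\leq\ell$, together with its vertex set $U$, is an $s$-configuration with $N(U,R)=0$, where $Q$ is any member of $R$. By Proposition~\ref{count}, the expected number of such configurations with excess at least $x$ is at most
\begin{equation}\label{first}
\mu p^xe^{-(1-o(1))ds},\qquad\text{where }\ \mu=n^{1+k/2}d^{k/2}.
\end{equation}
For $x=0$, the sum of \eqref{first} over $s>(1+\eps)(1+k/2)\log n/d$ is at most $n^{-\eps}$. This proves (a).\qed

\medskip
In the first assertion of Corollary~\ref{cor}, Theorem~\ref{main}(a) shows that w.h.p.\ all components of $D$ are singletons. These are exactly the maximal $k$-faces, and each has $\Gamma(R)=\ZZ$. This also proves the second assertion when $d\geq\frac23(1+k/2)\log n$.

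For smaller $d$ we may pass to a subsequence on which $\mu=O(1)$ or $\mu\to\infty$. In the first case $d\mu\to0$, so w.h.p.\ there are no $(k+1)$-faces, and then $Q_k$ implies that there are no $k$-faces. In the second case the expected number of maximal $k$-faces is $\Theta(\mu e^{-d})\to\infty$. Two distinct $(k+1)$-sets have no extension by an outside vertex with probability $(1+o(1))e^{-2d}$, and $n^ip^{\binom i2}\to\infty$ for $1\leq i\leq k$. So Chebyshev's inequality shows that $Q_k$ fails w.h.p.\qed

\section{Coda}\label{Coda}

Here we prove Theorem~\ref{tors}. As in Section~\ref{Pmain}, we assume $d\to\infty$ and $p<n^{-1/(2k+2)}$, and work on the w.o.p.\ event that \eqref{degen} holds, all components of $D$ have at most $\ell$ members, and $H_k(X;\ZZ)\cong\bigoplus\Gamma(R)$.

The edges used to grow a set $U$ from a $k$-face form a $(k+1)$-degenerate graph. Consequently
\begin{equation}\label{exc}
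\begin{gathered}
\text{if some $v\geq k+1$ vertices of $U$ span at least $(k+1)v-\tbinom{k+2}2+3$ edges,}\\
\text{then $U$ has excess at least 3.}
\end{gathered}
\end{equation}

\noindent\emph{Absence of torsion for $k=1$.}
Suppose $\Gamma(R)$ has torsion. We find a subgraph on the vertices of $R$ with $v$ vertices and at least $2v$ edges. By \eqref{exc} and \eqref{first}, such a component exists with probability at most $n^2p^4\sum_{s\geq1}e^{-(1-o(1))ds}+o(1)=o(1)$, which is what we want. The link with M\"obius bands used below is due to Dey, Hirani and Krishnamoorthy \cite{DHKr}.

The presentation matrix of $\Gamma(R)$, with rows indexed by edges and columns by triangles, is not totally unimodular. Take a minimal square submatrix, of order $m$, whose determinant is not $0$ or $\pm1$. By a theorem of Camion (see \cite[Theorem 19.3]{Sch}), each row and column of such a minimal submatrix has an even number of nonzero entries. Each column thus has exactly two, and hence so does each row. By minimality, the submatrix describes a single cyclic sequence of $m$ triangles, consecutive ones sharing an edge, which we call a \emph{rung}. The $m$ rungs are distinct, and the third side of each triangle is not a rung.

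Glue disjoint copies of the triangles along the rungs. The resulting surface is nonorientable, since the submatrix is nonsingular, and so is a M\"obius band with all its vertices on the boundary. Its boundary gives a closed walk in $G$ of length $m$ that uses no rung and visits all $v$ vertices of the triangles. In particular $m\geq v$. If the walk uses at least $v$ distinct edges, then with the rungs we have at least $2v$ edges. Otherwise it runs along a tree, so $m\geq2(v-1)$, and we have at least $3(v-1)\geq2v$ edges.

\medskip\noindent\emph{Presence of torsion.}
We may assume $d\leq\log n$. Let $F$ be the join of a clique $\rho$ of size $k-1$ with the square of the 7-cycle on $\ZZ/7$, and let
\[
R_F=\{\rho\cup\{i,i+1\}:\ i\in\ZZ/7\}.
\]
In the square of the cycle, the common neighbors of $i$ and $i+1$ are $i-1$ and $i+2$. So $R_F$ is a stopping set in the clique complex of $F$. With the natural orientations, its relations say that consecutive members sum to zero. Since 7 is odd, $\Gamma(R_F)=\ZZ/2$.

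Let $N$ be the number of induced copies of $F$ in $G$ for which no outside vertex extends a member of $R_F$. The graph $F$ has $k+6$ vertices and $\binom{k-1}2+7(k+1)$ edges, so its excess is 3. Hence
\[
\E N=\Theta(\mu p^3d^5e^{-7d}),\qquad\text{and}\qquad\mu p^3\geq n^\beta,\ \text{ where }\ \beta=\frac{(k-1)(k+4)}{2(k+1)}.
\]
A copy counted by $N$ gives a summand $\ZZ/2$ unless $R_F$ lies in a component of $D$ of size $s\geq8$. Such a component has excess at least 3, by \eqref{exc}, and accounts for at most $s^7$ copies. By \eqref{first}, the expected number of these copies is at most $\mu p^3e^{-(8-o(1))d}=o(\E N)$.

Suppose $k\geq2$ and $d\leq(\beta/7-\eps)\log n$, so that $\E N\to\infty$. Consider pairs of copies that share $a$ vertices of $\rho$ and $b$ other vertices of the first copy, where $a+b>0$. They share at most $\binom a2+ab+2b$ edges. If they also share $j$ members of $R_F$, their contribution to $\E N^2/(\E N)^2$ is
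\[
O\left(\frac{e^{jd}}{n^ap^{\binom a2}(np^{a+2})^b}\right).
\]
The denominator always tends to infinity. If $j>0$, then $a=k-1$ and the denominator is at least $n^\beta$, while $e^{jd}\leq e^{7d}=o(n^\beta)$. Disjoint pairs contribute $1+o(1)$. So w.h.p.\ $N\sim\E N$, and (b) follows.

Finally let $k=1$ and $d\leq\log\log n$, so that $\E N=\Theta(d^7e^{-7d})$. A nonempty proper subset of $V(F)$ of size $b$ spans fewer than $2b$ edges. Hence
\[
\E N(N-1)=O((\E N)^2+d^{14}p)=o(\E N).
\]
It follows that there is a summand $\ZZ/2$ with probability at least $(1-o(1))\E N$, which eventually exceeds $e^{-7d}$. This holds however slowly $d\to\infty$. So for every sufficiently large constant $d$, the probability exceeds $e^{-7d}$ for all large $n$.\qed

\medskip
Two questions remain. Is the constant in Theorem~\ref{tors}(b) sharp? And what is the least constant $d$ at which $X$ has a positive fraction of its $k$-faces supporting no nontrivial integral class? A natural candidate is the critical constant that Linial and Peled \cite{LP} found for Linial--Meshulam complexes over the reals. Our argument needs $D$ to be thin, and does not reach it.

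\end{document}
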